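# Approximating Subset Sum in Truly Sublinear Time per Item

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bringmann and Nakos showed that Subset Sum can be $(1-\varepsilon)$-approximated in time $\tilde O(n+T_{\rm MinConv}(1/\varepsilon))$. They asked whether the classical $O(n/\varepsilon)$ bound is essentially optimal when $\varepsilon$ is much smaller than $1/n$. The recent subquadratic algorithms for min-plus convolution do not help in that range. We show that the bound is not optimal. For every $\alpha>0$ there are $\delta>0$ and a randomized approximation scheme with running time
$$\tilde O\big((1/\varepsilon)^{1+\alpha}+n\,(1/\varepsilon)^{1-\delta}\big).$$
This is polynomially faster than $n/\varepsilon$ whenever $n$ and $1/\varepsilon$ are polynomially related. The same algorithm solves 0-1 Knapsack with capacity $W$ exactly in time $\tilde O(W^{1+\alpha}+nW^{1-\delta})$, which improves polynomially on Bellman's $O(nW)$ algorithm whenever $n$ and $W$ are polynomially related.

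## 1. Introduction

An instance of Subset Sum consists of positive integers $x_1,\dots,x_n$ and a target $t$. Write $x(Y)=\sum_{i\in Y}x_i$ and $\mathrm{OPT}=\max\{x(Y):x(Y)\le t\}$. An approximation scheme must return a set $Y$ with $(1-\varepsilon)\mathrm{OPT}\le x(Y)\le t$. As in [BN], $\tilde O$ hides factors polylogarithmic in $n$ and in the largest input number. All intervals are intervals of integers.

### 1.1 Previous results

Gens and Levner [GL] gave an $O(n/\varepsilon)$-time scheme. Kellerer et al. [KMPS] achieved $\tilde O(\min\{n/\varepsilon,\ n+1/\varepsilon^2\})$. Bringmann and Nakos [BN] proved that a $T(n)$-time algorithm for min-plus convolution (MinConv) gives a randomized scheme with time $\tilde O(n+T(1/\varepsilon))$. They also proved that a scheme with time $O((n+1/\varepsilon)^{2-\delta})$ gives a truly subquadratic algorithm for MinConv.

Alman and Vassilevska Williams [AV] recently found truly subquadratic algorithms for 3SUM and MinConv. The MinConv exponent has since been lowered to $1.9602$ by work of Wang and Zhou (see [Zho, CLMZ2]). The exponent of 3SUM, to which MinConv reduces, has been lowered to $1.965$ [CIMY] and further to $1.921$ [3S]. The best known bound for approximating Subset Sum is therefore
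$$\tilde O\big(\min\{\,n/\varepsilon,\ \ n+(1/\varepsilon)^{\mu}\,\}\big),\tag{1}$$
where $\mu$ is the best known MinConv exponent. All the exponents above exceed $1.9$. So for $\varepsilon\le n^{-1.12}$, the bound (1) is still the $n/\varepsilon$ of Gens and Levner. Whether it can be improved for $\varepsilon\ll 1/n$ is an open problem posed in [BN].

The same barrier appears for exact 0-1 Knapsack, which reduces to approximate Subset Sum with $1/\varepsilon=O(W)$ [BN]. In terms of $n$ and $W$, the known bounds are:

- $O(nW)$, by Bellman [Bel];
- $\tilde O(n+W^\mu)$, by the reduction of Cygan et al. [CMWW];
- $O(n+nW\log\log\log n/\log\log n)$, by Seddighin and Seddighin [SS].

The last of these, from December 2026, is the best known bound for $W=n^2$, for example. Algorithms parameterized by the largest weight [Bri, Jin, Zho] do not help there when weights are of order $W$.

Partition, the other problem studied in [BN], is now known to have an $\tilde O(n+1/\varepsilon)$-time scheme [CLMZ1].

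### 1.2 New results

**Theorem 1.** For every $\alpha>0$ there are $\delta>0$ and a randomized algorithm with running time
$$\tilde O\big((1/\varepsilon)^{1+\alpha}+n\,(1/\varepsilon)^{1-\delta}\big)$$
that, with high probability, returns a set $Y$ with $\min\{\mathrm{OPT},(1-\varepsilon)t\}\le x(Y)\le t$.

**Theorem 2.** For every $\alpha>0$ there is $\delta>0$ such that 0-1 Knapsack with $n$ items and capacity $W$ can be solved with high probability in time $\tilde O(W^{1+\alpha}+nW^{1-\delta})$. The algorithm returns an optimal solution, and also the optimal value for every capacity up to $W$.

Let $1/\varepsilon=n^c$ or $W=n^c$ for any constant $c>0$, and take $\alpha=1/(2c)$. The running time drops from $n^{c+1}$ to $\tilde O(n^{c+1-\delta'})$ for some $\delta'=\delta'(c)>0$. Thus we improve polynomially on (1), and on the Knapsack bounds, for every $c\ge 1/(\mu-1)$. This includes every $c\ge1.12$.

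The constant $\delta$ is very small and depends on $\alpha$. For $n\approx1/\varepsilon$, Theorem 1 is truly subquadratic but does not improve the exponent $\mu$. Under the Strong Exponential Time Hypothesis, the exponent $1+\alpha$ in the first term cannot be replaced by a constant below $1$ [ABHS].

Both theorems follow from an exact statement. Given an integer $\Delta\ge1$, call $u\in[0,t]$ *covered* if some set $Y$ satisfies $u-\Delta<x(Y)\le u$. Such a set is a *witness* for $u$.

**Theorem 3.** For every $\alpha\in(0,1)$ there is $\delta>0$ such that the following holds. Let $1\le\Delta\le t$ and $N=\lceil t/\Delta\rceil$. With high probability, the set of covered points can be computed exactly, as a list of intervals, in time $\tilde O(N^{1+\alpha}+nN^{1-\delta})$. A witness for any one covered point can then be found within the same time bound.

*Proof of Theorem 1.* We may assume $\alpha,\varepsilon<1$. Put $\Delta=\lceil\varepsilon t\rceil$ and return a witness $Y$ for the largest covered point $u$. If $u=t$, then $(1-\varepsilon)t\le t-\Delta+1\le x(Y)\le t$. Otherwise $u=\mathrm{OPT}+\Delta-1$, and so $x(Y)=\mathrm{OPT}$. ∎

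*Proof of Theorem 2.* Let the items have integer weights $w_i\ge1$ and profits $p_i\ge0$. Following the encoding in [BN], put
$$\Delta=1+\textstyle\sum_i p_i,\qquad x_i=3\Delta w_i-p_i,\qquad t=3\Delta W.$$
Then $N=3W$. A set of weight $w$ has its sum in $(3\Delta w-\Delta,\,3\Delta w]$, and no set of another weight covers a point of this interval. Hence the interval contains a covered point exactly when weight $w$ is attainable. Its smallest covered point is $3\Delta w-p$, where $p$ is the maximum profit at weight exactly $w$, and any witness for that point attains $p$. Prefix maxima over $w$ give the optimal values for all capacities. ∎

### 1.3 Idea of the proof

The covered set is a union of $O(N)$ intervals, so one item can be added in time $O(N)$. When item $i$ is added, an endpoint may stay, move by $x_i$, or disappear. It may also both stay and move, in which case we say that it *branches*. A constant fraction of the endpoints may move in every step, so even listing the changes is too slow.

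Our main observation is that few endpoints branch when the items arrive in random order. Endpoints correspond to $O(N)$ vertices of the Boolean cube, and a branching is an edge between two of them in direction $i$. These vertices span only $O(N\log N)$ edges. Hence the $j$-th item causes only $O(N\log N/j)$ branchings in expectation.

We therefore add a batch of items at once. If an endpoint does not branch, its decision on every item of the batch can be read from the table as it was before the batch. Its total displacement is then a weighted count. We compute all these counts algebraically, without listing the individual decisions. The few branching endpoints have a bounded-VC-dimension family of possible continuations, which we enumerate. A coarse FFT fills in the interiors of the intervals.

**Credit.** The edge-counting argument adapts the one-inclusion graph analysis of Haussler, Littlestone and Warmuth [HLW] from learning theory. Random orders have been used for Knapsack before, to concentrate partial weights (see, e.g., [HX]). Retaining the exact endpoints of long gaps comes from [KMPS, BN].

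The algebraic step, Proposition 4, is an unbalanced counting version of 3SUM. It follows the idea of [AV, CIMY] of computing selected outputs from shared encodings. It is related to the algorithm for $k$-SUM with odd $k$ in [CIMY], and we claim no priority for it. We prove the version we need from the non-rigidity of Fourier matrices [DL], expanding Kronecker powers in the spirit of [AW, Alm].

## 2. Tools

We use four published results.

**(T1) Isolation lemma [MVV].** Let $\mathcal A$ be a nonempty family of subsets of an $n$-element set. Give the elements independent weights, each uniform on $R$ consecutive integers. With probability at least $1-n/R$, the minimum-weight member of $\mathcal A$ is unique.

**(T2) Sauer–Shelah lemma [Sau, She].** A family $\mathcal P$ *shatters* $Q$ if every subset of $Q$ equals $P\cap Q$ for some $P\in\mathcal P$. A family of subsets of a $g$-element set that shatters no $K$-element set has at most $\sum_{i<K}\binom gi\le(g+1)^{K-1}$ members.

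**(T3) Circulant matrices are not rigid [DL].** For all $\kappa,\nu>0$ and all sufficiently large $q$, every complex $q\times q$ circulant matrix is the sum of a matrix of rank at most $\kappa q$ and a matrix with at most $q^\nu$ nonzero entries per row.

**(T4) Thin matrix products [Cop].** For every $\gamma>0$, an $H\times H^{1/6}$ matrix and an $H^{1/6}\times H$ matrix can be multiplied with $O(H^{2+\gamma})$ arithmetic operations. This is done by recursively applying a fixed bilinear algorithm with rational coefficients.

Section 6 derives the following proposition from (T3) and (T4). A *jump* of a function $\phi:\mathbb Z\to\{0,1\}$ is a point $z$ with $\phi(z)\ne\phi(z-1)$. Such a function is given by its jumps and one value.

**Proposition 4.** For every $\beta\in(0,1)$ there is $\eta>0$ such that the following holds. Suppose we are given a function $\phi:\mathbb Z\to\{0,1\}$ with at most $N$ jumps, at most $N^\beta$ pairs of integers $(y_i,\lambda_i)$, and a set $C$ of at most $N$ integers. Then all the sums
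$$\sum_i\lambda_i\,\phi(c+y_i)\qquad(c\in C)$$
can be computed in time $\tilde O(N^{1+\beta-\eta})$ with failure probability at most $\pi$. Here $\tilde O$ hides a polynomial in $\log N$, $\log(1/\pi)$ and the bit length of the input numbers.

## 3. Setup

Sections 3–5 prove Theorem 3. Discard all items with $x_i>t$. Set
$$K=\lceil 8/\alpha\rceil,\qquad \beta=\frac{\alpha}{16K},\qquad g=\lfloor N^\beta\rfloor,\qquad m=\lceil N^{\alpha/2}\rceil,\qquad \ell=\lfloor\log_2(5N)\rfloor .$$
Here $K$ and $\beta$ are constants. For large $N$ we have
$$g\ell/m\le N^{-\alpha/4},\qquad g^{2K}\le N^{\alpha/8}.\tag{2}$$
We assume (2). If it fails, then $N=O(1)$ and the plain steps defined below take total time $\tilde O(n)$.

### 3.1 Breaking ties

Let $R=2n(t+2)m^K$ and $M=16gnR$. Choose $r_1,\dots,r_n$ independently and uniformly from $[1,R]$, and put
$$y_i=Mx_i+r_i,\qquad D=M\Delta,\qquad T=M(t+1),\qquad \rho=D/4 .$$
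Then $T/D\le2N$, and $0\le r(Y)\le nR<M$ for every set $Y$. All these numbers have $O(\log(nt))$ bits.

For a set $J$ of items, define
$$S_J=\{y(Y):Y\subseteq J\},\qquad \Omega_J=\big(S_J+[0,D)\big)\cup[T,\infty).$$
For disjoint $I$ and $B$ we have $\Omega_{I\cup B}=\Omega_I+S_B$.

Every bounded maximal interval of $\Omega_J$ lies in $[0,T)$ and has at least $D$ points. So $\Omega_J$ has at most $2N+1$ maximal intervals, which we store in sorted order. A *plain step* computes $\Omega_{I\cup\{i\}}=\Omega_I\cup(\Omega_I+y_i)$ by merging two lists, in $O(N)$ operations.

It suffices to compute $\Omega_{\{1,\dots,n\}}$. Indeed, for $u\in[0,t]$ put $u^*=M(u+1)-1<T$. Then
$$u^*-y(Y)=M\big(u-x(Y)\big)+\big(M-1-r(Y)\big),$$
and the last term lies in $[0,M)$. Therefore
$$Y\text{ is a witness for }u\iff u^*-y(Y)\in[0,D).\tag{3}$$
In particular, $u$ is covered if and only if $u^*\in\Omega_{\{1,\dots,n\}}$.

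### 3.2 The order of the items

Partition the items into at most $g^4+1$ *buckets* according to the value of $\lfloor g^4x_i/t\rfloor$. Two items in the same bucket satisfy
$$|y_i-y_j|\le Mt/g^4+R\le 2DN/g^4.\tag{4}$$

Process the buckets in a fixed order. Within each bucket use a uniformly random order, independent of $r$. Add the first $m$ items of the bucket by plain steps, or all its items if there are fewer. Divide the remaining items into consecutive *batches* of $g$ items, and add the fewer than $g$ leftover items by plain steps.

These plain steps cost $O(g^4(m+g)N)=O(N^{1+\alpha})$ operations in total. It remains to add the batches.

### 3.3 Ends and admissible patterns

Fix a batch $B$, and let $I$ be the set of all items before it. Obtain a set $E$ from $\Omega_I$ by replacing every maximal interval $[a,b]$ with $[a+\rho,b-\rho]$, where $b=\infty$ is allowed. Each interval has at least $4\rho$ points, so none disappears. With $E'=E+S_B$, we get
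$$\Omega_I=E+[-\rho,\rho],\qquad \Omega_{I\cup B}=E'+[-\rho,\rho].\tag{5}$$
The margin $\rho$ will absorb the rounding errors of the coarse FFT. The definition also gives
$$E\supseteq\big(S_I+[\rho,3\rho)\big)\cup[T+\rho,\infty).\tag{6}$$

An *end* of a set $A\subseteq\mathbb Z$ is a pair $(s,\sigma)$ with $\sigma\in\{-1,+1\}$, $s\in A$ and $s+\sigma\notin A$. The set $E$ has at most $4N+1\le5N$ ends.

Every finite endpoint of a maximal interval of $\Omega_I$, other than a left endpoint at $T$, is the corresponding endpoint of some interval $y(Y)+[0,D)$. Hence, for every end $(s,\sigma)\ne(T+\rho,-1)$ of $E$, there is a set $Y\subseteq I$ with
$$s+\sigma=\begin{cases}y(Y)+\rho-1&\text{if }\sigma=-1,\\ y(Y)+3\rho&\text{if }\sigma=+1.\end{cases}\tag{7}$$

**Definition.** Let $(s,\sigma)$ be an end of $E$, and let $P\subseteq Q\subseteq B$. The set $P$ is *admissible on $Q$* for this end if
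$$s+\sigma+y(P)\notin E+S_Q .$$
The end *branches on $Q$* if every subset of $Q$ is admissible on $Q$.

Admissibility can be tested with $2^{|Q|}$ binary searches in $E$.

**Lemma 5.** Let $(z,\sigma)$ be an end of $E'$, and write $z=s+y(P)$ with $s\in E$ and $P\subseteq B$. Then $(s,\sigma)$ is an end of $E$, and for this end $P\cap Q$ is admissible on $Q$ for every $Q\subseteq B$.

*Proof.* Suppose $s+\sigma+y(P\cap Q)\in E+S_Q$. Adding $y(P\setminus Q)$ gives $z+\sigma\in E+S_B=E'$, a contradiction. The case $Q=\emptyset$ says that $s+\sigma\notin E$. ∎

## 4. Few ends branch

A *$k$-cube with direction set $Q$* is a family $\{Y\cup P:P\subseteq Q\}$, where $|Q|=k$ and $Y\cap Q=\emptyset$.

**Lemma 6.** A family $\mathcal F$ of at most $5N$ sets contains at most $5N\binom{\ell}{k}$ different $k$-cubes.

*Proof.* Call two sets neighbours if they differ in exactly one element. We first show by induction that every nonempty family $\mathcal G$ has a member with at most $\log_2|\mathcal G|$ neighbours in $\mathcal G$.

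This is clear if $|\mathcal G|=1$. Otherwise, split $\mathcal G$ according to an element that lies in some but not all members. By induction, the smaller part has a member with at most $\log_2|\mathcal G|-1$ neighbours in that part. This member has at most one neighbour in the other part.

Now delete the members of $\mathcal F$ one at a time, always choosing one with at most $\ell$ remaining neighbours. A $k$-cube is determined by its first deleted member together with $k$ of that member's remaining neighbours. ∎

For a set $J$ of items and a sign $\sigma$, let $\mathcal F_J^\sigma$ be the family of all $Y\subseteq J$ such that $y(Y)\le T$ and no $Y'\subseteq J$ satisfies
$$1\le\sigma\big(y(Y')-y(Y)\big)\le2\rho .$$
This family depends on $J$ and $r$, but not on the order of the items.

**Lemma 7.** For every fixed $J$, with probability at least $1-m^{-K}$ over $r$, we have $|\mathcal F_J^\sigma|\le5N$ for both signs $\sigma$.

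*Proof.* Distinct values of $y$ on $\mathcal F_J^\sigma$ lie in $[0,T]$ and differ by more than $2\rho$. So there are at most $T/(2\rho)+1\le5N$ such values. It suffices to show that $y$ is injective on both families with the stated probability.

Suppose two members of $\mathcal F_J^\sigma$ have the same $y$-value. Then they have the same $x$-value $v\in[0,t+1]$. Since $nR\le2\rho$, the definition of $\mathcal F_J^\sigma$ forces both to maximize $\sigma\,r(Y)$ over $\{Y\subseteq J:x(Y)=v\}$.

Apply (T1) with weights $-\sigma r_i$, and take a union bound over $v$ and $\sigma$. The probability of such a tie is at most $2(t+2)n/R=m^{-K}$. ∎

Let $V_k$ be the number of pairs consisting of an end of $E$ and a $k$-element set $Q\subseteq B$ on which that end branches.

**Lemma 8.** For every batch and every $1\le k\le K$, we have $\mathbb E[V_k]\le15N(g\ell/m)^k$.

*Proof.* Fix $k$ positions in the batch. Let $Q$ be the set of items at these positions, and put $J=I\cup Q$.

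Suppose the end $(s,\sigma)$ branches on $Q$. It is not the end $(T+\rho,-1)$, because $T+\rho-1+y(Q)\in E$. So we can choose $Y\subseteq I$ as in (7). By (6) and admissibility, every $P\subseteq Q$ satisfies
$$s+\sigma+y(P)\notin\big(S_J+[\rho,3\rho)\big)\cup[T+\rho,\infty).$$
Substitute (7) into this condition. In both cases it gives $y(Y\cup P)\le T$. For $\sigma=-1$ it also excludes $y(Y\cup P)-y(Y')\in[1,2\rho]$ for all $Y'\subseteq J$. For $\sigma=+1$ it excludes $y(Y')-y(Y\cup P)\in[1,2\rho]$.

Thus $\{Y\cup P:P\subseteq Q\}$ is a $k$-cube in $\mathcal F_J^\sigma$ with direction set $Q$. By (7), different ends with the same sign give different cubes.

Now condition on $r$ and on the set $J$. This fixes both families $\mathcal F_J^\sigma$. Let $j\ge m$ be the number of items of the current bucket that precede the batch. Under the conditioning, $Q$ is a uniformly random $k$-element subset of the $j+k$ items of $J$ in that bucket. If both families have size at most $5N$, Lemma 6 bounds the expected number of their cubes with direction set $Q$ by
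$$10N\binom{\ell}{k}\Big/\binom{j+k}{k}\le10N(\ell/m)^k.$$

Since $J$ is independent of $r$, Lemma 7 shows that the size condition fails with probability at most $m^{-K}$. In that case we use the bound $5N$ on the number of ends. So the expected number of ends branching on $Q$ is at most $15N(\ell/m)^k$. Summing over the at most $g^k$ choices of positions proves the lemma. ∎

Call the batch *good* if $V_1\le N^{1-\alpha/8}$ and $V_K=0$. Lemma 8 and (2) give $\mathbb E[V_1]\le15N^{1-\alpha/4}$ and $\mathbb E[V_K]\le15/N$. By Markov's inequality,
$$\Pr[\text{the batch is not good}]\le30N^{-\alpha/8}.\tag{8}$$

## 5. Adding a batch

Given $\Omega_I$, we compute $E$ and then perform four steps.

### Step 1: Move all ends at once

For an end $(s,\sigma)$ of $E$ and an item $i\in B$, define
$$a_i=\mathbf 1[s+\sigma+y_i\notin E],\qquad b_i=\mathbf 1[s+\sigma-y_i\notin E].$$
Since $s+\sigma\notin E$, we have $a_i=1$ exactly when $\{i\}$ is admissible on $\{i\}$. Likewise, $b_i=1$ exactly when $\emptyset$ is admissible on $\{i\}$.

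For every end, compute the three sums
$$\sum_{i\in B}a_iy_i,\qquad\sum_{i\in B}a_i,\qquad\sum_{i\in B}b_i .$$
This takes three calls to Proposition 4, with $\phi$ the indicator of $\mathbb Z\setminus E$ and with $5N$ in place of $N$. The time is $\tilde O(gN^{1-\eta})$.

Start with $Z=\emptyset$. For every end, insert $s+\sum_i a_iy_i$ into $Z$. *Flag* the end if $\sum_i(a_i+b_i)>g$.

A flagged end has $a_i=b_i=1$ for some $i$, so it branches on $\{i\}$. Hence at most $V_1$ ends are flagged.

### Step 2: Enumerate the continuations of flagged ends

Let $B_h$ consist of the first $h$ items of $B$. For a flagged end $(s,\sigma)$, define
$$\mathcal P_h=\{P\subseteq B_h:\ P\cap Q\text{ is admissible on }Q\text{ for all }Q\subseteq B_h\text{ with }|Q|\le K\}.$$
We have $\mathcal P_0=\{\emptyset\}$, and $P\in\mathcal P_h$ implies $P\cap B_{h-1}\in\mathcal P_{h-1}$. So we can compute $\mathcal P_h$ by testing both extensions of every member of $\mathcal P_{h-1}$. Finally, insert $s+y(P)$ into $Z$ for every $P\in\mathcal P_g$.

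*Abort* if more than $N^{1-\alpha/8}$ ends are flagged, or as soon as some $\mathcal P_h$ has more than $(g+1)^{K-1}$ members. After an abort, add the whole batch by $g$ plain steps instead.

Each test takes time $\tilde O(g^K)$, so a flagged end takes time $\tilde O(g\cdot g^{K-1}\cdot g^K)=\tilde O(g^{2K})$. By (2), the enumeration takes time $\tilde O(N)$ in total, and $|Z|=O(N)$.

If $\mathcal P_h$ shatters a $K$-element set $Q$, then the end branches on $Q$. By (T2), a good batch therefore never causes an abort. By (8), the expected cost of the plain steps after an abort is $\tilde O(gN\cdot N^{-\alpha/8})=\tilde O(N)$.

**Lemma 9.** If there is no abort, then $Z\subseteq E'$, and $z\in Z$ for every end $(z,\sigma)$ of $E'$.

*Proof.* Every inserted point has the form $s+y(P)$ with $s\in E$ and $P\subseteq B$. So $Z\subseteq E'$.

Let $(z,\sigma)$ be an end of $E'$, and write $z=s+y(P)$ as in Lemma 5. If $(s,\sigma)$ is flagged, then $P\in\mathcal P_g$ by that lemma, and Step 2 inserts $z$.

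Suppose it is not flagged. Lemma 5 gives $a_i=1$ for all $i\in P$ and $b_i=1$ for all $i\in B\setminus P$. These terms already contribute $g$ to $\sum_i(a_i+b_i)$, and this sum is at most $g$. Hence $a_i=0$ for all $i\notin P$. Step 1 therefore inserts $s+y(P)=z$. ∎

### Step 3: Compute the interiors coarsely

We compute a set $\Gamma$ with
$$E'\subseteq\Gamma\subseteq\Omega_{I\cup B}.\tag{9}$$

Let $\tau=\rho/4=D/16$ and $y_{\min}=\min_{i\in B}y_i$. For $i\in B$, put $d_i=\lfloor g(y_i-y_{\min})/\tau\rfloor$. By (4), $d_i\le32N/g^3$. So the pairs $(|P|,d(P))$ with $P\subseteq B$ fit in a table of size $O(N/g)$.

The usual dynamic program finds all attainable pairs in $O(N)$ operations. For each pair it keeps one subset, by back pointers, together with its exact $y$-sum. Let $A\subseteq S_B$ be the set of these sums. Two subsets with the same pair have $y$-sums that differ by less than $\tau$. Thus every element of $S_B$ is at distance less than $\tau$ from an element of $A$.

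Define
$$\bar E=\{\lfloor e/\tau\rfloor:e\in E,\ e<T\},\qquad \bar A=\{\lfloor a/\tau\rfloor:a\in A,\ a<T+\tau\}.$$
Both sets consist of nonnegative integers of size $O(N)$. Compute $\bar E+\bar A$ by FFT and put
$$\Gamma=[T,\infty)\ \cup\bigcup_{k\in\bar E+\bar A}\big[(k-1)\tau,\ (k+3)\tau\big).$$
This step takes time $\tilde O(N)$.

For the first inclusion in (9), consider a point $e+y(P)<T$ with $e\in E$ and $P\subseteq B$. Choose $a\in A$ with $|a-y(P)|<\tau$. Then $k=\lfloor e/\tau\rfloor+\lfloor a/\tau\rfloor$ lies in $\bar E+\bar A$, and $e+a\in[k\tau,(k+2)\tau)$. Hence $e+y(P)\in\Gamma$.

For the second inclusion, every $w\in\Gamma$ with $w<T$ is within distance $3\tau\le\rho$ of some $e+a$ with $e\in E$ and $a\in A$. By (5),
$$w-a\in\Omega_I\quad\text{for some }a\in A,\tag{10}$$
and so $w\in\Omega_{I\cup B}$.

### Step 4: Combine

Return $\Gamma\cup(Z+[-\rho,\rho])$. Sorting and merging the intervals takes time $\tilde O(N)$.

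**Lemma 10.** The returned set equals $\Omega_{I\cup B}$.

*Proof.* It is contained in $\Omega_{I\cup B}$ by (5), (9) and Lemma 9.

Conversely, let $w\in\Omega_{I\cup B}=E'+[-\rho,\rho]$. If $w\in E'$, then $w\in\Gamma$. Otherwise, let $z$ be a point of $E'$ nearest to $w$. Then $|w-z|\le\rho$, and $(z,\operatorname{sign}(w-z))$ is an end of $E'$. By Lemma 9, $z\in Z$. ∎

### Proof of Theorem 3

First suppose that all calls to Proposition 4 return correct answers. By Lemma 10 and induction, every table is exact. By (3), the last table gives the covered set.

**Running time.** Each batch takes expected time $\tilde O(gN^{1-\eta}+N)$, and there are at most $n/g$ batches. Including the plain steps of Section 3.2, the expected total time is
$$\tilde O\big(N^{1+\alpha}+nN^{1-\delta}\big),\qquad\delta=\min\{\eta,\beta\}.$$

**Witnesses.** Keep all tables and trace $u^*$ backwards. At a batch we have a point $w\in\Omega_{I\cup B}$ with $w<T$, and we need a set $P\subseteq B$ with $w-y(P)\in\Omega_I$.

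- If $w\in\Gamma$, scan $A$ for an element satisfying (10), and use its stored subset.
- Otherwise, $w$ is within distance $\rho$ of a point $s+y(P)\in Z$, and this $P$ works by (5). Either $P$ was stored in Step 2, or $P=\{i:a_i=1\}$ can be recomputed from the end $(s,\sigma)$ with $g$ binary searches.

This takes time $\tilde O(N)$ per batch. A plain step is reversed with one binary search. We finish with a set $Y$ such that $u^*-y(Y)$ lies in $\Omega_\emptyset$ and is less than $T$. By (3), $Y$ is a witness.

**Error probability.** Run each of the at most $3n$ calls to Proposition 4 with failure probability $1/(30n)$. Stop the computation after ten times the expected-time bound. With probability at least $0.8$, it finishes and all its tables are correct. Repeat it $O(\log(nt))$ times and output the most frequent covered set. To find a witness, trace back in every run and check the results directly. ∎

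## 6. Proof of Proposition 4

This section is independent of Sections 3–5, and its notation is local. As in Proposition 4, $\tilde O$ hides polynomial factors in bit lengths and in $\log(1/\pi)$.

### 6.1 Selected coefficients of many products

**Lemma 11.** For every $\theta\in(0,1)$ there is $\gamma>0$ such that the following holds. Let $f_1,\dots,f_H$ and $w_1,\dots,w_H$ be integer polynomials of degree less than $U$, where $H\ge U^\theta$. Any $M$ requested coefficients of the $H^2$ products $f_uw_v$ can be computed in total time
$$\tilde O\big(HU^{1+\theta/2}+MU^{\theta/2}+H^2U^{1-\gamma}\big).$$

*Proof.* **A decomposition of constant size.** Put $\nu=\theta/20$. Let $q=2b$ be a sufficiently large even constant with $b\ge2^{1/\nu}$. Let $\zeta$ be a primitive $2q$-th root of unity, and let $F=(\zeta^{2jk})_{0\le j,k<q}$ be the Fourier matrix. Then
$$F^{-1}[j,k]=q^{-1}\,\zeta^{-j^2}\,\zeta^{(j-k)^2}\,\zeta^{-k^2}.$$
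Since $q$ is even, $\zeta^{(j-k)^2}$ depends only on $j-k$ modulo $q$. So $F^{-1}$ is a circulant matrix up to scaling of its rows and columns. By (T3), we can write
$$F^{-1}=XY+S,$$
where $X$ is $q\times r$, $Y$ is $r\times q$, $r\le16^{-1/\nu}q$, and $S$ has at most $q^\nu$ nonzero entries per row.

Once the support of $S$ is fixed, this identity is a solvable polynomial system with algebraic coefficients. By the Nullstellensatz it has an algebraic solution. We may therefore assume that $F,X,Y,S$ have entries in one fixed number field. These constants depend only on $\theta$.

Assume that $U$ is large, since bounded $U$ is trivial. Set
$$\gamma=1/\log_2b,\qquad d=\lceil\log_bU\rceil,\qquad k=\lceil\nu d\rceil .$$
Then
$$b^d=O(U),\qquad U^\gamma\le2^d=O(U^\nu),\qquad q^d=O(U^{1+\nu}),\qquad q^{\nu d}\le q^k=O(U^{2\nu}).$$

**Shared transforms.** Write exponents in base $b$. This turns each polynomial into one in $d$ variables, of degree less than $b$ in each variable. Their products are cyclic convolutions on $\mathbb Z_q^d$ with no wrap-around.

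A coefficient of a univariate product is the sum of at most $2^d$ coefficients of the multivariate product. Indeed, in a representation $c=\sum_ic_ib^i$ with $0\le c_i<2b$, each digit has at most two choices given the earlier digits. It therefore suffices to compute $2^dM$ multivariate coefficients.

Compute $\hat f_u=F^{\otimes d}f_u$ and $\hat w_v=F^{\otimes d}w_v$ for all $u$ and $v$, one tensor factor at a time. This costs $\tilde O(Hq^d)=\tilde O(HU^{1+\nu})$.

Let $z_{uv}$ be the entrywise product of $\hat f_u$ and $\hat w_v$. We never write this vector down, but any one of its entries costs one multiplication. The multivariate product is
$$(F^{-1})^{\otimes d}z_{uv}=\sum_{J\subseteq\{1,\dots,d\}}G_J\,z_{uv},$$
where $G_J$ is the Kronecker product with factor $XY$ in the positions of $J$ and factor $S$ elsewhere. We compute the requested entries separately for each $J$.

**Terms with $|J|<k$.** A row of $G_J$ has at most $q^kq^{\nu d}=O(U^{4\nu})$ nonzero entries. Evaluate each requested entry directly. Over all such $J$, this costs
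$$\tilde O(2^d\cdot2^dM\cdot U^{4\nu})=\tilde O(MU^{6\nu}).$$

**Terms with $|J|\ge k$.** Reorder the coordinates so that the first $k$ belong to $J$. Then
$$G_J=(X^{\otimes k}\otimes\mathrm{Id})\,(\mathrm{Id}\otimes G')\,(Y^{\otimes k}\otimes\mathrm{Id}),$$
where $G'$ is a Kronecker product of $d-k$ matrices of size $q\times q$. We apply the three factors from right to left. The two intermediate vectors have length
$$\Lambda=r^kq^{d-k}\le16^{-d}q^d=8^{-d}b^d .$$

1. Fix one of the $\Lambda$ output indices $(a,\xi')$ of the rightmost factor. For all pairs $(u,v)$ we need
$$\sum_{\xi\in\mathbb Z_q^k}\Big(Y^{\otimes k}[a,\xi]\,\hat f_u(\xi,\xi')\Big)\cdot\hat w_v(\xi,\xi').$$
These values form the product of an $H\times q^k$ matrix and a $q^k\times H$ matrix. Let $H_0=\lceil U^\theta\rceil\le H$. For large $U$ we have $q^k=O(U^{\theta/10})\le H_0^{1/6}$. Apply (T4) to output blocks of size $H_0\times H_0$. This costs $\tilde O(H^2U^\gamma)$ per index, and $\tilde O(\Lambda H^2U^\gamma)$ for all indices.

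2. For each pair $(u,v)$, apply $\mathrm{Id}\otimes G'$ one tensor factor at a time. This costs $\tilde O(\Lambda H^2)$ in total.

3. Evaluate the leftmost factor only at the requested entries. Each is a sum of $r^k=O(U^{2\nu})$ terms.

Over all $J$, parts 1 and 2 cost
$$\tilde O(2^d\Lambda H^2U^\gamma)=\tilde O(4^{-d}b^dH^2U^\gamma)=\tilde O(H^2U^{1-\gamma}),$$
and part 3 costs $\tilde O(MU^{4\nu})$. Since $6\nu\le\theta/2$, the total is as claimed.

**Bit lengths.** All arithmetic is exact and takes place in a fixed number field. The computation has one layer of multiplications of input-dependent values. Before and after it there are $O(\log U)$ layers of fixed linear maps and a constant number of layers of sums with $U^{O(1)}$ terms. After clearing denominators, the coordinates of every value in a fixed basis have bit length linear in $\log U$ and the input bit length. So each operation takes time $\tilde O(1)$. ∎

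### 6.2 Selected entries of a sparse convolution

**Lemma 12.** For every $\beta\in(0,1)$ there is $\eta>0$ such that the following holds. Let $f,w:\mathbb Z\to\mathbb Z$ have at most $N$ and $N^\beta$ nonzero values, respectively, and let $C$ be a set of at most $N$ integers. The values
$$(f*w)(c)=\sum_{a+y=c}f(a)w(y)\qquad(c\in C)$$
can all be computed in time $\tilde O(N^{1+\beta-\eta})$ with failure probability at most $\pi$.

*Proof.* Let all input numbers be less than $2^L$ in absolute value. A nonzero number $a+y-c$ has at most $L+2$ prime divisors. Put $s=\lceil N^{\beta/2}\rceil$, so $w$ has at most $s^2$ nonzero values.

**Splitting into pieces.** Choose $p_0$ uniformly among the first $s(L+2)$ primes. Then $p_0=\tilde O(s)$.

Within each residue class modulo $p_0$, split the support of $f$ into as few pieces of size at most $\lceil N/s\rceil$ as possible. Split the support of $w$ in the same way into pieces of size at most $s$. This gives $f=\sum_uf_u$ and $w=\sum_vw_v$, each with at most $s+p_0$ pieces.

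A *request* is a triple $(u,v,c)$ with $c\in C$ such that the residues of $f_u$ and $w_v$ sum to $c$ modulo $p_0$. The value $(f*w)(c)$ is the sum of $(f_u*w_v)(c)$ over the requests containing $c$.

Let $n_i$ and $g_i$ be the numbers of support points of $f$ and $w$ in residue class $i$. Let $\Theta$ count the triples $(a,y,c)\in\operatorname{supp}f\times\operatorname{supp}w\times C$ with $a+y\equiv c\pmod{p_0}$. The number of requests is at most
$$\sum_{c\in C}\ \sum_{i+j\equiv c}\Big(\frac{sn_i}{N}+1\Big)\Big(\frac{g_j}{s}+1\Big)\le\frac{\Theta}{N}+N(2s+p_0).$$

At most $Ns^2$ triples satisfy $a+y=c$. Every other triple is counted in $\Theta$ with probability at most $1/s$. Thus $\mathbb E[\Theta]\le Ns^2+N^2s\le2N^2s$. With probability at least $1/2$, there are at most $N(6s+p_0)$ requests.

We can count the requests in time $\tilde O(Np_0)$. So $O(\log(1/\pi))$ trials find such a prime $p_0$, except with probability $\pi/2$. Fix this prime and list the requests.

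**Answering the requests.** Choose $p$ uniformly among the first $20N(L+2)$ primes. All of these are at most some $U=\tilde O(N)$. Reduce positions modulo $p$, so that every piece becomes a polynomial of degree less than $U$.

For a request $(u,v,c)$, add the coefficients at $c\bmod p$ and $(c\bmod p)+p$ in the product of the two polynomials. The result is $(f_u*w_v)(c)$ unless $p$ divides a nonzero number $a+y-c$ with $a\in\operatorname{supp}f_u$ and $y\in\operatorname{supp}w_v$. There are at most $\lceil N/s\rceil s\le2N$ such pairs $(a,y)$. Hence each answer is correct with probability at least $9/10$.

Repeat this with logarithmically many independent primes $p$, and take the majority answer for each request. Then all answers are correct except with probability $\pi/2$.

For each $p$, obtain the required coefficients from Lemma 11 with $\theta=\beta/2$, $M=\tilde O(sN)$ and
$$H=\max\{s+p_0,\lceil U^\theta\rceil\}=\tilde O(s),$$
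padding with zero polynomials. The time is
$$\tilde O\big(sN^{1+\beta/4}+s^2N^{1-\gamma}\big)=\tilde O(N^{1+\beta-\eta}),\qquad\eta=\min\{\beta/4,\gamma\}.\qquad∎$$

### 6.3 From sparse functions to step functions

*Proof of Proposition 4.* After translating $C$, the numbers $y_i$ and the function $\phi$, we may assume that all $c\in C$ and all $y_i$ lie in $[0,2^L)$. Here $L$ is at most the input bit length plus $O(1)$.

For $0\le h<L$ and $e\in\{0,1,2\}$, define
$$\psi_{h,e}(z)=\phi(2^{h+1}z+2^he)-\phi(2^{h+1}z).$$
If $\psi_{h,e}(z)\neq0$, then $\phi$ has a jump in $(2^{h+1}z,\,2^{h+1}(z+1)]$. These intervals are disjoint for different $z$. So $\psi_{h,e}$ has at most $N$ nonzero values, and they can be listed in time $\tilde O(N)$.

Write $c^{(h)}=\lfloor c/2^h\rfloor$, and let $e_h(c,y)$ be the sum of the $h$-th bits of $c$ and $y$. Then
$$c^{(h)}+y^{(h)}=2\big(c^{(h+1)}+y^{(h+1)}\big)+e_h(c,y).$$
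Telescoping the values $\phi\big(2^h(c^{(h)}+y^{(h)})\big)$ from $h=0$ to $h=L$ gives
$$\phi(c+y)=\phi(0)+\sum_{h=0}^{L-1}\psi_{h,\,e_h(c,y)}\big(c^{(h+1)}+y^{(h+1)}\big).$$

For each $h$, split both $C$ and the numbers $y_i$ according to their $h$-th bit. In each of the four combinations, $e=e_h(c,y_i)$ is constant. The contribution of that combination to the sum for $c$ is $(\psi_{h,e}*w)(c^{(h+1)})$, where $w(z)$ is the sum of $\lambda_i$ over the selected $i$ with $y_i^{(h+1)}=-z$.

Thus $4L$ calls to Lemma 12, each with failure probability $\pi/(4L)$, compute all the contributions. Adding $\phi(0)\sum_i\lambda_i$ gives the required sums. ∎

This completes the proofs of Theorems 1–3.
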